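# The Zero-Noise Limit of the Linear Response for Quadratic Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary density of the quadratic family $t-x^2$ with additive noise of size $\epsilon$. At almost every mixing stochastic parameter, we prove that its $L^1$ distance from the SRB density is asymptotic to an explicit constant times $\epsilon^{1/2}\log(1/\epsilon)$. The $L^1$ norm of its derivative in $t$ is asymptotic to an explicit constant times $\epsilon^{-1/2}\log(1/\epsilon)$. Moreover, this derivative has no limit as $\epsilon\to0$, even as a distribution. This answers, for the quadratic family, a question of Baladi, Benedicks and Schnellmann.

## 1. Introduction

Suppose that a chaotic map is run with a small amount of noise. How far is its stationary measure from the SRB measure, and what happens to its linear response as the noise is switched off? The quadratic family $f_t(x)=t-x^2$ is the basic test case. Additive noise makes the stationary measure differentiable in $t$ (see [GG]). Without noise, the SRB measure is Hölder of every exponent below $1/2$ on large sets of parameters, and it is not Lipschitz at mixing Misiurewicz–Thurston parameters [BBS]. Baladi, Benedicks and Schnellmann therefore proposed to differentiate first and remove the noise afterwards. They asked whether a limit exists in some weak topology; see also the survey [Ba]. As for the stationary measures themselves, convergence is known in the weak topology [KK, BY] and in $L^1$ [BV, S], but these works do not identify the rate. Lin's numerical and heuristic study [Lin] points to the exponent $1/2$. Rates for expanding and piecewise expanding maps were obtained in [GM]. To our knowledge, both problems have remained open for quadratic maps.

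Our goal is to settle both for mixing quadratic maps. Let $\rho_{t,\epsilon}$ be the stationary density and $\rho$ the SRB density. For almost every mixing stochastic parameter we prove (Theorem 5.1) that
$$\|\rho_{t,\epsilon}-\rho\|_{L^1}\sim\frac{\rho(0)\kappa_0}{\chi}\,\epsilon^{1/2}\log\frac1\epsilon,\qquad \|\partial_t\rho_{t,\epsilon}\|_{L^1}\sim\frac{\rho(0)\kappa_1}{\chi}\,\epsilon^{-1/2}\log\frac1\epsilon .$$
Here $\chi$ is the Lyapunov exponent, and $\kappa_0,\kappa_1>0$ are explicit. We also prove that the divergence survives integration against an observable. Unless the observable has the same average on all periodic orbits, its response is at least a constant times $\epsilon^{-1/2}$ along a sequence $\epsilon\to0$, almost surely in $t$ (Theorem 6.4).

Our approach comes from the work of Bahsoun, Galatolo, Nisoli and Niu [BGNN] on computing linear response. They write the response as a resolvent applied to an explicit term, and control the error by telescoping against a nearby operator. They also transfer convergence to equilibrium from one operator to the other by a finite-time comparison. For them the nearby operator has finite rank. Here the two operators are those of the noisy and the noiseless map, and the explicit term is a sum of square-root singularities carried by the critical orbit.

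Several other tools are borrowed. The singularities are described in [R], and their relation with Abel's integral appears in [BS]. Bound periods come from [BC], and their use with noise from [BY, BV]. We also use Tsujii's distortion sum [T1], hyperbolic times [Al], and Birkhoff sums regarded as distributions [GS].

In Section 2 we give two abstract comparison results. In Section 3 we introduce the maps and bound the resolvent of the noisy operator. In Section 4 we expand the stationary density and its derivative. Section 5 contains the $L^1$ asymptotics, and Section 6 treats observables. Section 7 is an appendix with the proofs of the technical lemmas.

## 2. A general framework for the comparison

Let $U$ be a compact interval. We write $\|\cdot\|$ for the $L^1$ norm and $V_0$ for the functions in $L^1(U)$ with zero integral. Let $\mathcal L$ and $P$ be positive, integral-preserving operators on $L^1(U)$, and let $\mathcal L$ fix a probability density $\rho$. We first combine the comparison of [BGNN] with Doeblin's argument.

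**Proposition 2.1.** *Suppose that $N\ge1$, $w\in(0,1)$ and a class $\mathcal D$ of probability densities satisfy the following.*

1. *For every probability density $u$ we have $P^Nu\ge w\bar u$, where $\bar u$ is an average of densities $P^mg$ with $g\in\mathcal D$ and $N/2\le m\le N$.*
2. *$\|\mathcal L^mg-\rho\|\le1/4$ for $g\in\mathcal D$ and $N/2\le m\le N$.*
3. *$\sum_{j<N}\|(P-\mathcal L)\mathcal L^jg\|\le1/4$ for $g\in\mathcal D$.*

*Then $\|P^N\|_{V_0}\le1-w/2$. In particular $P$ fixes a unique probability density, and $\|(\mathrm{Id}-P)^{-1}\|_{V_0}\le2N/w$.*

*Proof.* Since $P^m-\mathcal L^m=\sum_{j<m}P^{m-1-j}(P-\mathcal L)\mathcal L^j$, assumptions (2) and (3) give $\|\bar u-\rho\|\le1/2$. For two probability densities $u,u'$ we obtain
$$\|P^Nu-P^Nu'\|\le2(1-w)+w\|\bar u-\bar u'\|\le2-w.$$
Apply this to the normalized positive and negative parts of an element of $V_0$. ∎

**Proposition 2.2.** *Let $\Delta,Y,g_1,\dots,g_K\in V_0$ and $g_0=0$. Suppose that $\|(\mathrm{Id}-P)^{-1}\|_{V_0}\le B$ and*
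$$(\mathrm{Id}-P)\Delta=\sum_{k=1}^K(g_k-Pg_{k-1})+E.$$
*Then*
$$\Big\|\Delta-\sum_{k<K}g_k-Y\Big\|\le B\big(\|E\|+\|g_K-(\mathrm{Id}-\mathcal L)Y\|+\|(P-\mathcal L)Y\|\big).$$

*Proof.* The operator $\mathrm{Id}-P$ sends the function on the left to $E+g_K-(\mathrm{Id}-\mathcal L)Y+(P-\mathcal L)Y$. ∎

## 3. Quadratic maps with small noise

### 3.1. The maps

Fix $t\in(1,2)$ and write $f=f_t$. The interval $I=[-\beta,\beta]$, with $\beta=(1+\sqrt{1+4t})/2$, is invariant, and $|f'|<4$ on it. Set
$$c_k=f^k(0),\qquad D_k=Df^k(c_1),\qquad S_k=\sum_{i<k}\frac{|D_i|}{|c_{i+1}|}.$$
We call $[c_2,c_1]$ the core. We write $B_r=(-r,r)$ and $W_h=[c_1-h,c_1+h]$. The transfer operator of $f$ on $L^1(\mathbb R)$ is $\mathcal L$, and $\operatorname{Var}$ is the variation on $\mathbb R$.

**Definition 3.1.** The parameter $t$ is *admissible* if $f$ is topologically mixing on the core and $\chi=\lim_k\frac1k\log|D_k|$ exists and is positive. It is *typical* if, in addition, the critical orbit is equidistributed with respect to the absolutely continuous invariant probability $\mu$, and $\chi=\int\log|f'|\,d\mu$.

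Mixing Misiurewicz–Thurston parameters are admissible. By Avila and Moreira [AM1, AM2], almost every mixing parameter with an absolutely continuous invariant probability is typical. These parameters form a set of positive measure.

From now on $t$ is admissible. Then $f$ is Collet–Eckmann, and the following facts are known.

- **(F1)** The measure $\mu=\rho\,dx$ exists and is supported on the core, where $\rho$ is bounded away from zero [K]. Moreover $|I\cap f^{-n}A|\le C|A|^{1/2}$ for all $n$ and all intervals $A$ [NS].
- **(F2)** There is $\theta<1$ such that $\|\mathcal L^nu-\rho\int u\|\le C\theta^n\operatorname{Var}u$ for $u$ supported in $I$ ([KN]; see also [BV] and Remark 7.1).
- **(F3)** There are $r_0>0$ and $\lambda>1$ such that, if an interval $A$ meets $I$ and $|A|\le r_0$, every component of $f^{-n}A$ has length at most $C\lambda^{-n}$ [PRS].
- **(F4)** $J:=\sum_{i\ge0}1/D_i\ne0$ [T2].

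### 3.2. Basic estimates

Put $\ell=\log(1/\epsilon)$. We write $a\lessapprox b$ if, for every $\eta>0$, we have $a\le\epsilon^{-\eta}b$ for small $\epsilon$. Since $|D_k/D_{k-1}|=2|c_k|$, admissibility gives, uniformly for $1\le k\le C\ell$ with any fixed $C$,
$$|c_k|^{-1}\lessapprox1,\qquad e^{\chi k}\lessapprox|D_k|\lessapprox e^{\chi k},\qquad S_k\lessapprox e^{\chi k}.\tag{3.1}$$
Given $\gamma\in(0,1/14]$, set
$$r=\epsilon^{1/2-\gamma},\qquad K=\lfloor(1-4\gamma)\ell/\chi\rfloor,\qquad\text{so that}\qquad r^2S_K\lessapprox\epsilon^{2\gamma}.$$
Constants $C,c>0$ do not depend on $\epsilon$ or $\gamma$, and $\epsilon$ is small in terms of all other data. We also set
$$\Gamma=\sum_{i\ge0}|D_i|^{-1},\qquad \operatorname{osc}(u,h)=\sup_{|y|\le h}\|u(\cdot+y)-u\|.$$
The next three lemmas are proved in Section 7.

**Lemma 3.2.** *Suppose that $hS_p\le1/16$.*

1. *For $i\le p$ we have $|D_i|/2\le|Df^i|\le2|D_i|$ on $W_h$, and $\operatorname{Var}(\mathcal L^iu)\le C|D_i|^{-1}\operatorname{Var}u$ for $u$ supported in $W_h$. For $i<p$ we have $|f^i|\ge|c_{i+1}|/2$ on $W_h$.*
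2. *If $|\alpha_i|\le\alpha\le h/(4\Gamma)$, then $(f+\alpha_p)\circ\dots\circ(f+\alpha_1)=f^p\circ\Theta$ on $W_{h/2}$, where $\Theta$ takes values in $W_h$ and*
$$\Theta(x)=x+\sum_{i=1}^p\frac{\alpha_i}{D_i}+O(\alpha hS_p),\qquad\log\Theta'=O(\alpha S_p).$$

**Lemma 3.3.**

1. *$\operatorname{osc}(\mathcal L^nu,h)\le C(n+1)h^{1/2}\operatorname{Var}u$ for $u$ supported in $I$.*
2. *The limit $\rho(0):=\lim_{h\to0}\mu(B_h)/2h$ exists and is positive.*
3. *If $\sigma=\rho(0)1_{B_r}$ and $\rho^*=\rho-\sum_{k=1}^K\mathcal L^k\sigma$, then $\operatorname{osc}(\rho^*,\epsilon)\lessapprox\epsilon^{1/2+\gamma}$.*

**Lemma 3.4.** *Fix $M'>0$. There is $\lambda_1>1$ with the following property for small $\epsilon$. If $x_0,\dots,x_n\in I$ satisfy $|x_{j+1}-f(x_j)|\le M'\epsilon$ and $|x_j|\ge\sqrt\epsilon$ for $j<n$, then $\prod_{j<n}|f'(x_j)|\ge c\sqrt\epsilon\,\lambda_1^n$.*

Call $u$ a *spike* if it is supported in $I$ and, for some $x_0$, is nondecreasing on $(-\infty,x_0)$ and satisfies $0\le u\le(x_0-x)_+^{-1/2}$. Here $y_+^{-1/2}$ means $0$ for $y\le0$. Truncating a spike at height $H$ changes it by at most $1/H$ in $L^1$ and leaves variation at most $2H$. Hence (F2) gives
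$$\Big\|\mathcal L^mu-\rho\int u\Big\|\le C\theta^{m/2}.\tag{3.2}$$
Now let $u$ be an integral of spikes against a signed measure of bounded total variation, with $\|u\|\le C\epsilon^a$ and $a>0$ fixed. Splitting the sum at $m=C\ell$ gives
$$\sum_{m\ge0}\Big\|\mathcal L^mu-\rho\int u\Big\|\le C\ell\epsilon^a.\tag{3.3}$$

### 3.3. The noisy transfer operator

Let $\omega_1,\omega_2,\dots$ be independent, with a density $q$ of bounded variation supported in $[-1,1]$. Uniform noise is allowed. Fix $M>0$. For $|s|\le M$, put $\xi_n=\omega_n+s$ and consider
$$X_n=f(X_{n-1})+\epsilon\xi_n=f_{t+\epsilon s}(X_{n-1})+\epsilon\omega_n .$$
If $t<b<\beta$, this chain preserves $U=[-b,b]$ for small $\epsilon$. Its transfer operator is $P=\mathcal K\mathcal L$, where $\mathcal K$ is convolution with the law of $\epsilon\xi_1$. The derivative $\mathcal K'=\partial_s\mathcal K$ exists in the strong sense. It is convolution with a measure of zero mass and total variation $\operatorname{Var}q$. Thus
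$$\|(\mathcal K-\mathrm{Id})u\|+\|\mathcal K'u\|\le C\operatorname{osc}(u,\epsilon).\tag{3.4}$$
All estimates below are uniform in $|s|\le M$.

**Proposition 3.5.** *For small $\epsilon$, the operator $P$ fixes a unique probability density $\rho_{t+\epsilon s,\epsilon}$ on $U$, and $\|(\mathrm{Id}-P)^{-1}\|_{V_0}\le C\ell^4$.*

*Proof.* We apply Proposition 2.1 with $N=\lfloor\ell^2\rfloor$. Let $\mathcal D$ consist of the uniform densities on subintervals of $U$ of length at least $\epsilon^{1/5}$. Assumption (2) follows from (F2). By (3.4) and Lemma 3.3(1), the sum in assumption (3) is at most $CN^2\epsilon^{1/2-1/5}$.

To verify assumption (1), start the chain at any point of $U$. Since $q$ is bounded below on some interval, the law of $X_1$ dominates $c$ times the uniform law on an interval $A_1$ of length $c\epsilon$. Condition on $\xi_2,\xi_3,\dots$, and let $A_j$ be the image of $A_1$ at time $j$. Stop at the first $j$ such that
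$$\operatorname{dist}(A_j,0)\le\sqrt\epsilon+\ell^2|A_j|.$$
Lemma 3.4 gives $j\le C\ell$. The logarithm of the distortion of $A_1\to A_j$ is at most $j/\ell^2$. So the conditional law of $X_j$ dominates $c$ times the uniform law on $A_j$. Put $d=|A_j|$.

If $d\ge\epsilon^{1/5}$, we have reached $\mathcal D$. Otherwise there are two cases.

- If $\sqrt\epsilon<d<\epsilon^{1/5}$, put $h'=d^2$. Then $A_j\subset B_{2\ell^2d}$ and $|f(A_j)|\ge d^2/4$. The image of the uniform law on $A_j$ has density at least $(4\ell^2d^2)^{-1}$ on $f(A_j)$.
- If $d\le\sqrt\epsilon$, put $h'=\epsilon$. Condition on $X_j\in A_j$, and let $\xi_{j+1}$ vary instead.

In both cases the conditional law of $X_{j+1}$ dominates a multiple of the uniform law on an interval of length $ch'$ in $W_{C\ell^4h'}$. The total weight retained is at least $c\ell^{-2}$.

Let $p=\lfloor\chi^{-1}\log(\epsilon^{1/10}/h')\rfloor$. By (3.1), $\ell^4h'S_p\to0$. By Lemma 3.2, the next $p$ steps map this interval with bounded distortion onto one of length at least $ch'|D_p|\ge\epsilon^{1/5}$, whatever the noise.

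Every time used here is at most $C\ell$ and is determined by the variables conditioned on up to that time. The later noise therefore remains independent. The Markov property gives assumption (1) with $w=c\ell^{-2}$. ∎

By uniqueness, the choice of $b$ does not matter. For $\epsilon>0$ the operator $P$ is norm continuous in the parameter and in $\epsilon$. So $\|P^N\|_{V_0}<1$ is an open condition, and the stationary density is continuous where it holds. Define
$$\Delta^0=\rho_{t+\epsilon s,\epsilon}-\rho,\qquad\Delta^1=\partial_s\rho_{t+\epsilon s,\epsilon}.$$
Subtracting the fixed point equations at two nearby values of $s$ shows that $\Delta^1$ exists in $L^1$ and is continuous in the parameters. We have
$$(\mathrm{Id}-P)\Delta^0=(\mathcal K-\mathrm{Id})\rho,\qquad(\mathrm{Id}-P)\Delta^1=\mathcal K'\mathcal L\rho_{t+\epsilon s,\epsilon}.\tag{3.5}$$

## 4. An expansion of the density and of its derivative

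### 4.1. The approximating terms

By Lemma 3.2, the noise received along the critical orbit acts like a single displacement of the critical value. This leads to the definitions
$$Z_j=\sum_{i<j}\frac{\omega_{i+1}}{D_i},\qquad J_j=\sum_{i<j}\frac1{D_i}\qquad(1\le j\le\infty),\qquad Z=Z_\infty .$$
Let $\zeta_j$ be the density of $Z_j+sJ_j$, so that $\operatorname{Var}\zeta_j\le\operatorname{Var}q$. The signed measures
$$\nu^0_j=\zeta_j\,dz-\delta_0,\qquad\nu^1_j=\partial_s\zeta_j=-J_j\zeta_j'$$
have zero mass, uniformly bounded supports and uniformly bounded total variations.

The image of Lebesgue measure on $B_r$ under $y\mapsto c_1+z-y^2$ has density
$$e_z(x)=(c_1+z-x)^{-1/2}\,1_{\{0<c_1+z-x<r^2\}},\qquad\text{and}\qquad\|e_z-e_{z'}\|\le4|z-z'|^{1/2}.\tag{4.1}$$
For $i=0,1$ put
$$v^i_j=\int e_{\epsilon z}\,d\nu^i_j(z),\qquad Y^i=\sum_{j\ge K}\mathcal L^{j-1}v^i_K .$$
The series converges by (3.2). We omit the superscript when a statement holds for both values.

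The density $\zeta_\infty$ is the convolution of $\zeta_j$ with a probability measure carried by $B_{Ce^{-\chi j/2}}$, and $|J-J_j|\le Ce^{-\chi j/2}$. Hence (4.1) gives
$$\|v_j\|\le C\epsilon^{1/2},\qquad\|v_j-v_\infty\|\le C\epsilon^{1/2}e^{-\chi j/4}.\tag{4.2}$$
We write $u\approx u'$ if $\|u-u'\|\lessapprox\epsilon^{1/2+\gamma}$.

**Lemma 4.1.** *For $1\le j\le K$,*
$$(P^j-\mathcal L^j)\sigma\approx\rho(0)\mathcal L^{j-1}v^0_j,\qquad\partial_sP^j\sigma\approx\rho(0)\mathcal L^{j-1}v^1_j .$$

*Proof.* Fix $\xi_1,\dots,\xi_j$ and put $z=\sum_{i<j}\xi_{i+1}/D_i$. The first step sends $1_{B_r}$ to $e_{\epsilon\xi_1}$. By Lemma 3.2 with $h=4r^2$, the remaining steps equal $f^{j-1}\circ\Theta$, where
$$|\Theta(c_1+\epsilon\xi_1)-c_1-\epsilon z|\lessapprox\epsilon^{1+2\gamma},\qquad|\Theta'-1|\lessapprox\epsilon^{4\gamma}.$$
By the second bound, the push-forward $\Theta_*e_{\epsilon\xi_1}$ is at $L^1$ distance $\lessapprox r\epsilon^{4\gamma}$ from the translate of $e_0$ that has the same right endpoint. The first bound and (4.1) then give $\Theta_*e_{\epsilon\xi_1}\approx e_{\epsilon z}$.

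Thus the image of $1_{B_r}$ after $j$ steps is $\approx\mathcal L^{j-1}e_{\epsilon z}$, uniformly in the noise. Both sides are continuous $L^1$-valued functions of the noise. Integrate against $\prod_iq(\xi_i-s)$ to get the first statement. For the second, integrate against the $s$-derivative of this product, which is a measure of total variation at most $j\operatorname{Var}q$. ∎

**Lemma 4.2.** *We have $\|Y\|\le C(1+\gamma\ell)\epsilon^{1/2}$ and $\operatorname{osc}(\mathcal LY,\epsilon)\lessapprox\epsilon^{1/2+\gamma}$.*

*Proof.* Define $\tilde v$ and $\tilde Y$ like $v_K$ and $Y$, with each $e_z$ truncated at height $\epsilon^{-1/2-\gamma}$. Then $\int\tilde v=0$ and $\|\tilde v-v_K\|\le C\epsilon^{1/2+\gamma}$. So $\tilde Y\approx Y$ by (3.3).

Put $g=\mathcal L^{K-1}\tilde v$, so that $\tilde Y=\sum_{m\ge0}\mathcal L^mg$. We have $\|g\|\le C\epsilon^{1/2}$. Lemma 3.2(1) and (3.1) give $\operatorname{Var}g\le\epsilon^{1/2-6\gamma}$. By (F2) and Lemma 3.3(1),
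$$\|\mathcal L^mg\|\le C\epsilon^{1/2}\min(1,\theta^m\epsilon^{-6\gamma}),\qquad\operatorname{osc}(\mathcal L^mg,\epsilon)\le C\epsilon^{1/2-6\gamma}\min\big((m+1)\epsilon^{1/2},\theta^m\big).$$
Sum over $m$ and use $1-6\gamma\ge1/2+\gamma$. ∎

### 4.2. The expansion

**Theorem 4.3.** *Let $t$ be admissible and $0<\gamma\le1/14$. For $i=0,1$,*
$$\Big\|\Delta^i-\rho(0)\Big(\sum_{j=1}^{K-1}\mathcal L^{j-1}v^i_j+Y^i\Big)\Big\|\lessapprox\epsilon^{1/2+\gamma}.$$

*Proof.* We use Proposition 2.2 with $B=C\ell^4$ and with $\rho(0)Y^i$ in place of $Y$. Take $g_k=(P^k-\mathcal L^k)\sigma$ if $i=0$, and $g_k=\partial_sP^k\sigma$ if $i=1$.

Since $(\mathrm{Id}-\mathcal L)Y^i=\mathcal L^{K-1}v^i_K$, Lemma 4.1 bounds the second error term. Since $(P-\mathcal L)Y^i=(\mathcal K-\mathrm{Id})\mathcal LY^i$, Lemma 4.2 and (3.4) bound the third. It remains to show that $E\approx0$. Lemma 4.1 then allows us to replace each $g_k$ by $\rho(0)\mathcal L^{k-1}v_k^i$.

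For $i=0$ we have $g_k-Pg_{k-1}=(\mathcal K-\mathrm{Id})\mathcal L^k\sigma$. By (3.5), $E=(\mathcal K-\mathrm{Id})\rho^*$, and this is $\approx0$ by Lemma 3.3(3).

For $i=1$ we have $g_k-Pg_{k-1}=\mathcal K'\mathcal LP^{k-1}\sigma$. The case already proved gives
$$\mathcal L\rho_{t+\epsilon s,\epsilon}=\rho+\mathcal L\Delta^0\approx\rho^*+\sum_{k=1}^K\mathcal LP^{k-1}\sigma+\rho(0)\mathcal LY^0 .$$
By (3.5), $E\approx\mathcal K'(\rho^*+\rho(0)\mathcal LY^0)$. This is $\approx0$ by (3.4) and Lemmas 3.3(3) and 4.2. ∎

## 5. The rate in the zero-noise limit

In this section $s=0$. Put
$$\psi(x)=\mathbb E\,(Z-x)_+^{-1/2},\qquad\kappa_0=\int_{\mathbb R}\big|\psi(x)-(-x)_+^{-1/2}\big|\,dx,\qquad\kappa_1=|J|\int_{\mathbb R}|\psi'(x)|\,dx .$$
Thus $\kappa_i=\|V^i_\infty\|<\infty$, where $V_j^i(x)=\int(z-x)_+^{-1/2}d\nu^i_j(z)$. Abel's identity
$$\int_{\mathbb R}(z-x)_+^{-1/2}(x-a)_+^{-1/2}\,dx=\pi\,1_{\{z>a\}}\tag{5.1}$$
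shows that if $V_j$ vanishes on a half-line $(a,\infty)$, then so does $\nu_j$. Together with (F4), this gives $\kappa_0,\kappa_1>0$.

**Theorem 5.1.** *If $t$ is admissible, then for small $\epsilon$ both $\|\rho_{t,\epsilon}-\rho\|$ and $\epsilon\|\partial_t\rho_{t,\epsilon}\|$ lie between $c\,\epsilon^{1/2}$ and $C\epsilon^{1/2}\log(1/\epsilon)$. If $t$ is typical, then*
$$\lim_{\epsilon\to0}\frac{\|\rho_{t,\epsilon}-\rho\|}{\epsilon^{1/2}\log(1/\epsilon)}=\frac{\rho(0)\kappa_0}{\chi},\qquad\lim_{\epsilon\to0}\frac{\|\partial_t\rho_{t,\epsilon}\|}{\epsilon^{-1/2}\log(1/\epsilon)}=\frac{\rho(0)\kappa_1}{\chi}.$$

*Proof.* The two quantities in the first statement are $\|\Delta^0\|$ and $\|\Delta^1\|$. The upper bounds follow from Theorem 4.3, (4.2) and Lemma 4.2.

Put $u_j=\mathcal L^{j-1}v_j$ for $j\le K$. By Lemma 3.2, $\|u_j\|=\|v_j\|$, and $u_j$ is supported within distance $\lessapprox\epsilon^{2\gamma}$ of $c_j$. Removing the cutoff in (4.1) gives
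$$\big\|v_j-\epsilon^{-1/2}V_j\big((\cdot-c_1)/\epsilon\big)\big\|\le C\epsilon/r=C\epsilon^{1/2+\gamma}.\tag{5.2}$$

*The general lower bound.* For $2\le j\le K$ we have $|c_j-c_1|=c_{j-1}^2$. By (3.1), $u_j$ therefore vanishes on $W_{2\epsilon}$. Also $Y=u_K+\mathcal LY$, and $\mathcal LY$ vanishes to the right of $c_1$. So the integral of $|\mathcal LY|$ over $W_{2\epsilon}$ is at most $\operatorname{osc}(\mathcal LY,2\epsilon)$. It follows that $\Delta\approx\rho(0)v_1$ on $W_{2\epsilon}$. Since $\nu_1\ne0$ is carried by $[-1,1]$, the function $V_1$ is not zero on $[-2,2]$. Now (5.2) gives the lower bound.

*The asymptotics.* Let $t$ be typical. By (4.2) and (5.2),
$$\sum_{j<K}\|u_j\|=(\kappa+o(1))K\epsilon^{1/2}.$$
We show that cancellation between the $u_j$ is negligible. Pointwise,
$$\Big|\sum_ju_j\Big|\ge\sum_j|u_j|-2\sum_{i<j}\min(|u_i|,|u_j|).\tag{5.3}$$
Let $\tau_j=\epsilon|D_{j-1}|$. By (4.1) and Lemma 3.2, the integral of $|u_j|$ over any interval of length $R$ is at most $C\epsilon^{1/2}(R/\tau_j)^{1/2}$. Its integral over $\{|x-c_j|>R\}$ is at most $C\epsilon^{1/2}(\tau_j/R)^{1/2}$. Splitting at distance $R=(\tau_i\tau_j)^{1/2}$ from $c_i$, we get
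$$\int\min(|u_i|,|u_j|)\le C\epsilon^{1/2}(\tau_i/\tau_j)^{1/4}.\tag{5.4}$$

This integral vanishes unless $|c_i-c_j|\le\epsilon^\gamma$. In that case we claim that, with $m=j-i>0$,
$$\tau_j/\tau_i=|Df^m(c_i)|\ge e^{\chi m/2}.$$
Put $a=\gamma/(4\log4)$. For $m\ge a\ell$ the claim follows from (3.1). For $m<a\ell$, let $n=\lceil a\ell/m\rceil$, so that $a\ell\le nm\le2a\ell$. For $l\le nm$ we have
$$|c_{i+l+m}-c_{i+l}|\le4^l\epsilon^\gamma\le\epsilon^{\gamma/2}.$$
Since $|c_{i+l}|^{-1}\lessapprox1$, this gives $|Df^{nm}(c_i)|=(1+o(1))|Df^m(c_i)|^n$. By (3.1) the left side is at least $2e^{\chi nm/2}$, and the claim follows.

The sum of the integrals in (5.4) is therefore at most
$$C\epsilon^{1/2}\sum_{m\ge1}e^{-\chi m/8}\,\#\{i<K:|f^m(c_i)-c_i|\le\epsilon^\gamma\}.$$
For each fixed $m$ the cardinality is $o(K)$. Indeed, $f^m$ has finitely many fixed points, and the critical orbit is equidistributed for the nonatomic measure $\mu$. By dominated convergence the whole expression is $o(K\epsilon^{1/2})$.

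Combining (5.3), Theorem 4.3 and Lemma 4.2, we find
$$\frac{\|\Delta^i\|}{\epsilon^{1/2}\ell}=\frac{(1-4\gamma)\rho(0)\kappa_i}{\chi}+O(\gamma)+o(1).$$
Let $\epsilon\to0$ and then $\gamma\to0$. ∎

## 6. The response of an observable

### 6.1. A response formula

Let $\varphi$ be Lipschitz on $[-2,2]$, and set
$$\Phi(t,\epsilon)=\int\varphi\,\rho_{t,\epsilon}\,dx,\qquad\Phi(t,0)=\int\varphi\,d\mu,\qquad\bar\varphi=\varphi-\Phi(t,0).$$
Fix $z_0=\min(1/2,\beta-t)$. For $-1\le z\le z_0$ define
$$\Psi(u)=\sum_{j\ge0}\int\bar\varphi\,\mathcal L^ju\,dx,\qquad a_z(x)=(c_1+z-x)_+^{-1/2}1_{\{x>c_1-1\}},\qquad G(z)=\Psi(a_z).$$
By (3.2) the series for $G$ converges uniformly, so $G$ is bounded and continuous.

**Proposition 6.1.** *If $t$ is admissible, there is $\gamma'>0$ such that, for $i=0,1$ and uniformly in $|s|\le M$,*
$$\int\varphi\,\Delta^i\,dx=\rho(0)\int G(\epsilon z)\,d\nu^i_\infty(z)+O(\epsilon^{1/2+\gamma'}).$$

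*Proof.* Take $\gamma=1/14$ and integrate the expansion of Theorem 4.3 against $\bar\varphi$. We replace each $v_j$ by $v_\infty$.

For $j\le\ell/6$, the function $\varphi\circ f^{j-1}$ has Lipschitz constant at most $C4^j$. So its integrals against $v_j$ and $v_\infty$ are both $O(4^j\epsilon)=O(\epsilon^{3/4})$. For $\ell/6<j<K$ use (4.2). For $j\ge K$ use (4.2) and (3.3). We obtain $\rho(0)\Psi(v_\infty)$, with an error of the stated size.

Finally, $\int(a_{\epsilon z}-e_{\epsilon z})\,d\nu_\infty(z)$ has $L^1$ norm at most $C\epsilon/r$. By (3.3), the value of $\Psi$ on it is $O(\ell\epsilon^{1/2+\gamma})$. ∎

### 6.2. The response has no limit

We say that $\varphi$ is *nondegenerate at $t$* if it has different averages on two periodic orbits in the core. The next lemma is proved in Section 7.

**Lemma 6.2.** *Let $t$ be typical. There are $H\ge1$, $\vartheta<1$ and infinitely many $n$ such that*
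$$|D_m|\le\vartheta^{n-m}|D_n|,\qquad S_m\le H\vartheta^{n-m}|D_n|\qquad(0\le m\le n).\tag{6.1}$$
*For these $n$, put $h=1/|D_n|$ and $G_n(z)=h^{-1/2}(G(hz)-G(0))$. If $1\le\Lambda\le z_0/h$ and $|z|,|z'|\le\Lambda$, then*
$$|G_n(z)-G_n(z')|\le C|z-z'|^{1/2}\log\frac{4\Lambda^2}{|z-z'|}.$$

In particular, a subsequence of $G_n$ converges locally uniformly on $\mathbb R$. Every such limit $G_\infty$ vanishes at $0$ and has sublinear growth.

**Lemma 6.3.** *If $t$ is typical and $\varphi$ is nondegenerate at $t$, then no such limit is identically zero.*

*Proof.* Suppose that $G_n\to0$ locally uniformly along a subsequence. For an interval $A=(a,a')\subset(-1,z_0)$, put
$$\langle A\rangle=\frac{\Psi(1_{c_1+A})}{|A|},\qquad m_A(z)=\frac{(a'-z)_+^{-1/2}-(a-z)_+^{-1/2}}{\pi|A|}.$$
By (5.1), $\langle A\rangle=\int_{-1}^{z_0}G\,m_A\,dz$.

Let $A,A'\subset[-1,1]$ have lengths bounded below. Then $m_A-m_{A'}$ is bounded in $L^1$, has zero integral over $\mathbb R$, and vanishes for $z>1$. It is $O(|z|^{-5/2})$ for $z\le-2$, since the leading terms cancel. Rescaling gives
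$$\langle hA\rangle-\langle hA'\rangle=\int_{-1/h}^1G_n\,(m_A-m_{A'})\,dz+O(h).$$
By Lemma 6.2 and the boundedness of $G$, we have $|G_n(z)|\le C|z|^{1/2}\log(4|z|)$ for $-1/h\le z\le-1$. Hence
$$\langle hA\rangle-\langle hA'\rangle\to0\quad\text{uniformly over such pairs.}\tag{6.2}$$

We now contradict (6.2). By (6.1) and Lemma 3.2, $f^n$ maps $W_{h/(16H)}$ with bounded distortion onto a neighbourhood of $c_{n+1}$ of definite size. After passing to a subsequence, these images contain a fixed open interval $T$ of the core.

Nondegeneracy provides a point $x_*$ of the core, of some period $m$, with
$$\varsigma:=\sum_{j<m}\bar\varphi(f^jx_*)\ne0.$$
This point is repelling. It is not on the critical orbit, because that orbit is equidistributed. By mixing, $f^l(x')=x_*$ for some $x'\in T$ and some $l$, and then $Df^l(x')\neq0$.

Take a small fixed interval $Q$ centred at $x_*$. Pull it back $k$ times around the cycle, then by $f^l$ to a neighbourhood of $x'$, and then by $f^n$ into $W_{h/(16H)}$. Call the result $c_1+hA_k$. For fixed $k$, the length of $A_k$ is bounded below.

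Put $n_k=n+l+km$. The inverse branch just used extends to the concentric interval of length $2|Q|$. By Koebe's estimate (7.1), the image under $\mathcal L^{n_k}$ of the uniform density on $c_1+hA_k$ has bounded variation. By (F2), the value of $\Psi$ on this image is $O(1)$. On $c_1+hA_k$, (6.1) and the contraction of the inverse branch at $x_*$ give
$$\sum_{j<n_k}\bar\varphi\circ f^j=\sum_{j<n}\bar\varphi(c_{j+1})+k\varsigma+O(1).$$
Both bounds are uniform in $k$ and $n$. Thus $\langle hA_k\rangle-\langle hA_0\rangle=k\varsigma+O(1)$. A large fixed $k$ contradicts (6.2). ∎

**Theorem 6.4.** *Let $\varphi$ be Lipschitz. For almost every typical parameter $t$ at which $\varphi$ is nondegenerate,*
$$\limsup_{\epsilon\to0}\epsilon^{1/2}|\partial_t\Phi(t,\epsilon)|>0\qquad\text{and}\qquad\limsup_{\epsilon\to0}\epsilon^{-1/2}|\Phi(t,\epsilon)-\Phi(t,0)|>0 .$$

*Proof.* Consider the set of typical parameters where one of these upper limits, fixed once and for all, is zero. It is measurable by the continuity noted in Section 3.3. By the theorems of Egorov and Lebesgue, almost every point $t$ of this set is a density point of a subset $\Omega$ on which the convergence to zero is uniform. We show that $\varphi$ is degenerate at such a point.

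Take a subsequence with $G_n\to G_\infty$, where these functions are defined at the parameter $t$. For $a>0$ and $u\in\mathbb R$, put
$$F_a(u)=\mathbb E\,G_\infty(aZ+Ju).$$
This is a $C^1$ function of $u$, since $Z$ has a density of bounded variation. Proposition 6.1, with $\epsilon=ah$ and $s=u/a$, gives
$$h^{-1/2}\big(\Phi(t+hu,ah)-\Phi(t,0)\big)\to\rho(0)F_a(u),\qquad h^{1/2}\partial_t\Phi(t+hu,ah)\to\rho(0)F_a'(u),$$
locally uniformly in $u$. Since $t$ is a density point of $\Omega$, every $u$ is a limit of points $u_n$ with $t+hu_n\in\Omega$.

If the first upper limit vanishes on $\Omega$, we conclude that $F_a'=0$ for every $a$. Let $a\to0$. Since $J\ne0$, the function $G_\infty$ is constant.

If the second vanishes on $\Omega$, then $\Phi(t',ah)-\Phi(t',a'h)=o(h^{1/2})$ uniformly for $t'\in\Omega$. So $F_a=F_{a'}$ for all $a,a'>0$. Letting $a'\to0$, we get
$$\mathbb E\,G_\infty(x+aZ)=G_\infty(x)\qquad\text{for all }x\text{ and all }a>0.$$
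Every mollification of $G_\infty$ satisfies the same identity. Differentiating twice at $a=0$ and using $\mathbb EZ^2>0$, we see that each mollification is affine. Sublinear growth then forces $G_\infty$ to be constant.

In both cases $G_\infty\equiv G_\infty(0)=0$, and Lemma 6.3 shows that $\varphi$ is degenerate at $t$. ∎

### 6.3. An example

Take $\varphi(x)=x$. Its average on the orbit of period two is $1/2$. Its value at the fixed point in the core is $(\sqrt{1+4t}-1)/2>1/2$. So it is nondegenerate at every admissible parameter, and we obtain the following.

**Corollary 6.5.** *For almost every mixing stochastic parameter, the derivative in $t$ of the stationary mean is unbounded as $\epsilon\to0$. In particular, $\partial_t\rho_{t,\epsilon}$ has no limit in the sense of distributions.*

**Remark 6.6.** Some hypothesis on $\varphi$ is necessary. For $\varphi(x)=x+x^2$, stationarity gives $\Phi(t,\epsilon)=t+\epsilon\,\mathbb E\omega_1$. The null set in Theorem 6.4 may depend on $\varphi$, and the theorem concerns upper limits only. By Theorem 5.1, its exponents cannot be improved.

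## 7. Appendix: proofs of the technical lemmas

Since $f$ has negative Schwarzian derivative, an inverse branch $g$ of $f^n$ on an open interval $A$ satisfies $(g''/g')'\ge\frac12(g''/g')^2$. As $g''/g'$ does not blow up inside $A$, this yields Koebe's estimate
$$|g''(x)/g'(x)|\le2/\operatorname{dist}(x,\partial A).\tag{7.1}$$

### 7.1. Proof of Lemma 3.2

Suppose that $|Df^j|\le2|D_j|$ on $W_h$ for $j<i$, where $i\le p$. Then $|f^j-c_{j+1}|\le2h|D_j|\le|c_{j+1}|/2$ there. Hence, for $x,x'\in W_h$,
$$\Big|\log\frac{Df^i(x)}{Df^i(x')}\Big|\le4S_p|x-x'|\le\frac12.\tag{7.2}$$
This closes the induction. Also
$$\operatorname{Var}(\mathcal L^iu)=\operatorname{Var}(u/|Df^i|)\le C|D_i|^{-1}(\operatorname{Var}u+S_p\|u\|),$$
and $\|u\|\le h\operatorname{Var}u$. This proves (1).

For (2), set $\Theta_0x=x$ and define $\Theta_i$ by $f^i(\Theta_ix)=f^i(\Theta_{i-1}x)+\alpha_i$. Each step moves the point by at most $2\alpha/|D_i|$, so all the points stay in $W_h$. By (7.2),
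$$\Theta_ix-\Theta_{i-1}x=\frac{\alpha_i}{D_i}\big(1+O(hS_p)\big),\qquad\log\frac{\Theta_i'(x)}{\Theta_{i-1}'(x)}=O\Big(\frac{\alpha S_p}{|D_i|}\Big).$$
Sum over $i$ and put $\Theta=\Theta_p$. ∎

### 7.2. Proof of Lemma 3.3

Let $f^n$ be monotone on an interval $T$. Use (7.1) at points more than $2h$ from $\partial f^n(T)$, and the trivial bound elsewhere. This gives
$$\operatorname{osc}(\mathcal L^n1_T,h)\le C\sum_{x_0\in\partial T}\int_T\min\Big(1,\frac h{|f^nx-f^nx_0|}\Big)dx.\tag{7.3}$$
Put $\rho_n=\mathcal L^n1_I$.

*Proof of (1).* Cut an interval $A\subset I$ at the critical points of $f^n$. The images of the endpoints of the pieces lie among $c_1,\dots,c_n$ and the two points of $f^n(\partial A)$. For each such point $v$, (F1) and a dyadic decomposition give
$$\int\min(1,h/|x-v|)\,\rho_n(x)\,dx\le Ch^{1/2}.$$
By (7.3), this proves (1) for $u=1_A$. The coarea formula extends it to functions of bounded variation.

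*Proof of (2).* Choose $N=O(\ell)$ such that $\|\rho_N/|I|-\rho\|\le\epsilon^2$ and $\lambda^{-N}\le\epsilon^2$. For $n\le N+\ell/\chi$, the images of the monotonicity intervals of $f^n$ in $I$ have their endpoints among $-\beta,c_1,\dots,c_n$. By (3.1) these points avoid an interval $B_{2d}$ with $d^{-1}\lessapprox1$.

Then (7.1) gives $|\rho_n'|\le2\rho_n/d$ on $B_d$. Since $\|\rho_n\|\le4$, it follows that
$$\rho_n+|\rho_n'|\lessapprox1\quad\text{on }B_d.\tag{7.4}$$
With $m_\epsilon=\rho_N(0)/|I|$, we obtain $\int_{B_h}|\rho-m_\epsilon|\lessapprox h^2$ for $\epsilon/2\le h\le\epsilon^{1/4}$.

In particular, the averages of $\rho$ on $B_h$ for $h\in[\epsilon/2,\epsilon]$ differ from $m_\epsilon$ by $\lessapprox\epsilon$. Summing over dyadic scales shows that $\rho(0)$ exists and that $|m_\epsilon-\rho(0)|\lessapprox\epsilon$. The limit is positive by (F1). We also get
$$\|\rho1_{B_r}-\sigma\|\lessapprox r^2.\tag{7.5}$$

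*Proof of (3).* By Lemma 3.2 and (3.1), $f^j(B_r)\cap B_r=\emptyset$ for $1\le j<K$. Let $E$ be the set of points of $I$ that avoid $B_r$ at times $0,\dots,K-1$. Then
$$\rho=\sum_{k=1}^K\mathcal L^k(\rho1_{B_r})+\mathcal L^K(\rho1_E).$$
Put $n=N+K$ and $E'=I\cap f^{-N}E$. By (7.5), $\rho^*$ is at $L^1$ distance $\lessapprox\epsilon^{1-2\gamma}$ from $\mathcal L^n1_{E'}/|I|$.

Cut $E'$ at the critical points of $f^n$, and apply (7.3) with $h=\epsilon$ to each piece $T$. The endpoints $\pm\beta$ contribute $O(\lambda^{-n})$ by (F3). Every other endpoint is mapped by some $f^{n-k}$ to a point $y_0$, where either

- $y_0=0$ and $K<k\le n$, or
- $y_0=\pm r$ and $1\le k\le K$.

The interval $f^{n-k}(T)$ starts at $y_0$ and extends away from $0$, and $f^k$ is monotone on it. Apply Lemma 3.2 as long as $y^2S_{k-1}\le1/16$, and use monotonicity beyond that range. With (3.1), this gives
$$\min\big(e^{\chi k}(y^2-y_0^2),1\big)\lessapprox|f^ky-f^ky_0|\qquad(y\in f^{n-k}T).$$
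The pieces $T$ are disjoint. So the total contribution of a given $k$ and $y_0$ is
$$\lessapprox\ \epsilon+\int_{|y|>|y_0|}\min\Big(1,\frac{\epsilon e^{-\chi k}}{y^2-y_0^2}\Big)\rho_{n-k}(y)\,dy .$$
The part of the integral outside $B_d$ is $\lessapprox\epsilon$. Inside $B_d$ we use (7.4). For $y_0=0$ we obtain $\lessapprox(\epsilon e^{-\chi K})^{1/2}\le C\epsilon^{1-2\gamma}$. For $y_0=\pm r$ we obtain $\lessapprox\epsilon/r=\epsilon^{1/2+\gamma}$. There are $O(\ell)$ values of $k$, and (3) follows. ∎

**Remark 7.1.** Fact (F2) for functions supported in the core implies it on $I$. Discard an $e^{-cn}$-neighbourhood of $\partial I$; the rest enters the core in $O(cn)$ steps. Then average the resulting function on a partition of the core of mesh $e^{-cn}$, and take $c$ small. The error is controlled by Lemma 3.3(1), whose proof does not use (F2).

### 7.3. Proof of Lemma 3.4

Fix $\lambda_1\in(1,\lambda)$ with $\log\lambda_1\le\chi/6$, and let $\delta$ be small.

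*True orbits outside $B_\delta$.* Let $y_0,\dots,y_m$ be an orbit in $I$ with $|y_j|\ge\delta$ for $j<m$. We claim that
$$|Df^m(y_0)|\ge c_\delta\lambda^m,\qquad\text{and}\qquad|Df^m(y_0)|\ge\delta^{1/8}\lambda^m\ \text{ if }|y_m|\le\delta.\tag{7.6}$$
Take an open interval $A\ni y_m$ of length at most $r_0$, and pull it back along the orbit. By (F3), pullbacks of order $k>k_0$, where $k_0=O(\log(1/\delta))$, are shorter than $\delta$. They therefore avoid $0$.

In the first case, take $A$ centred at $y_m$ and so small, depending only on $\delta$, that the first $k_0$ pullbacks are also shorter than $\delta$. In the second case, take $A=B_R$ with
$$R=\min(r_0/2,|c_1|,\dots,|c_{k_0}|)=\delta^{o(1)}\qquad(\delta\to0).$$
In both cases no pullback contains $0$. Now (7.1) and (F3) give $|Df^m(y_0)|\ge c|A|\lambda^m$, which proves (7.6).

*Pseudo-orbits outside $B_\delta$.* Choose $m_0$ with $c_\delta\lambda^{m_0}\ge2\lambda_1^{m_0}$. By compactness, for small $\epsilon$ the bounds (7.6) hold, up to a factor $2$, for pseudo-orbits of length at most $m_0$. Split a longer segment into blocks of length $m_0$ and a remainder. We see that any $m$ consecutive steps outside $B_\delta$ expand by at least $\frac12c_\delta\lambda_1^m$. If they are followed by an entry into $B_\delta$, they expand by at least $\frac12\delta^{1/8}\lambda_1^m$.

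*Returns.* Suppose that $d=|x_j|\in[\sqrt\epsilon,\delta)$, and let $p=\lfloor\frac3{2\chi}\log(1/d)\rfloor$. Then $x_{j+1}\in W_{Cd^2}$, the noise is at most $M'd^2$, and $d^2S_p\le d^{1/2-o(1)}$ as $d\to0$.

By Lemma 3.2, the $i+1$ steps starting at $x_j$ expand by at least $cd|D_i|$ for each $i\le p$. This is always at least $c\sqrt\epsilon\,\lambda_1^{i+1}$. For $i=p$ it equals $d^{-1/2+o(1)}$, which exceeds $2\delta^{-1/8}\lambda_1^{p+1}$ if $\delta$ is small.

Divide the pseudo-orbit into segments outside $B_\delta$, possibly empty, alternating with these return periods. Each complete pair expands by at least $\lambda_1$ to the power of its length. Only the last pair can be incomplete, and it costs at most a factor $c\sqrt\epsilon$. ∎

### 7.4. Proof of Lemma 6.2

Put $b_j=\log^+(\delta/|c_j|)$. Since $t$ is typical, the averages of $b_j$ converge to $\int\log^+(\delta/|x|)\,d\mu$, which is less than $\chi/3$ for small $\delta$. Therefore
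$$\log|D_n|-\sum_{j\le n}b_j-\chi n/3\to\infty.$$
Let $n$ be a time at which this sequence exceeds all its earlier values, and put $\vartheta=e^{-\chi/3}$. Then $|D_m|e^{b_{m+1}}\le\vartheta^{n-m}|D_n|$ for $m<n$. Since $1/|c_{m+1}|\le e^{b_{m+1}}/\delta$, this proves (6.1).

For the second statement, let $d=h|z-z'|\le2\Lambda h$ and $u=d^{-1/2}(a_{hz}-a_{hz'})$. Then $\|u\|\le4$. For $2\Lambda h\le R\le1$,
$$\int_{\mathbb R\setminus W_R}|u|+\Big|\int_{W_R}u\Big|\le C(d/R)^{1/2}.\tag{7.7}$$
We must show that the terms $\Psi_j=\int\bar\varphi\,\mathcal L^ju$ have sum $O(\log(4\Lambda^2h/d))$. Each of them is $O(1)$. Let $C_1$ be a large constant.

*Early terms.* If $n-j\ge C_1(1+\log\Lambda)$, take $R=2\Lambda h\vartheta^{-(n-j)/2}$. By (6.1), $RS_j\le1/16$ and $R\le1$. The oscillation of $\bar\varphi\circ f^j$ on $W_R$ is at most $CR|D_j|$. So (7.7) gives
$$|\Psi_j|\le C\Lambda\vartheta^{(n-j)/2}+C\vartheta^{(n-j)/4}.$$
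These terms have bounded sum.

*Late terms.* Let $j=n+i$ with $i\ge0$, and let $a>0$ be a small constant. Put
$$R=2\Lambda he^{ai},\qquad m=n-\lceil C_1(1+\log\Lambda+ai)\rceil.$$
Truncate $a_{hz}$ and $a_{hz'}$ at height $e^{ai}d^{-1/2}$. If $m\ge0$, then $RS_m\le1/16$ and $R\le1$, and we also restrict to $W_R$. If $m<0$, we replace $m$ by $0$ and do not restrict.

The resulting function $\tilde u$ satisfies $\|u-\tilde u\|\le Ce^{-ai/2}$ and $\operatorname{Var}\tilde u\le Ce^{ai}/d$. Since $|D_n|\le4^{n-m}|D_m|$, Lemma 3.2(1) gives
$$\operatorname{Var}(\mathcal L^m\tilde u)\le Ce^{ai}4^{n-m}h/d.$$
By (F2), if $a$ is small enough,
$$|\Psi_j|\le Ce^{-ai/2}+C\theta^{i/2}\Lambda^Ch/d .$$
Since $4\Lambda^2h/d\ge2\Lambda$, the terms with $i\ge C\log(4\Lambda^2h/d)$ have bounded sum. The number of terms not yet counted is $O(\log(4\Lambda^2h/d))$. ∎
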